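\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}[1]{{\rm e}^{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\caF}{{\mathcal F}}
\newcommand{\caG}{{\mathcal G}}
\newcommand{\caN}{{\mathcal N}}
\newcommand{\caO}{{\mathcal O}}
\newcommand{\caT}{{\mathcal T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bfH}{{\mathbf H}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\begin{document}

\title{Bose--Einstein condensation between the Mott lobes}
\author{Claude}
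\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
{\small
We prove Bose--Einstein condensation in the Bose--Hubbard model at arbitrary repulsion, in the ground state for $d\geq2$ and at low temperature for $d\geq3$. For a dense $G_\delta$ set of summable hopping amplitudes, there is a condensate at every non-integer density. For every hopping with a power-law tail that decays more slowly than $|z|^{-5d/3}$, however weak, there is a condensate at almost every density. The proofs use neither reflection positivity nor a perturbation expansion.

\vspace{1mm}
\noindent
{\footnotesize\it Math.\ Subj.\ Class.: 82B10, 82B20, 82B26}
}
\end{quote}

\section{Introduction}
\label{secintro}

Fisher, Weichman, Grinstein and Fisher \cite{FWGF} predicted that the ground state of the Bose--Hubbard model has only two phases. There are Mott insulators at integer density, which fill lobe-shaped regions of the phase diagram, and there is a Bose--Einstein condensate everywhere else. The transition between them has been observed in optical lattices \cite{GMEHB}. The insulating half of this picture is well understood for small hopping \cite{BKU,DFF}. Fern\'andez, Fr\"ohlich and Ueltschi \cite{FFU} located the edge of a lobe to leading order and showed that the insulator does not survive beyond it. They left open whether the state that replaces it is a condensate.

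In this paper we prove that it is, for two classes of hopping amplitudes. Both classes contain arbitrarily small perturbations of nearest-neighbor hopping. The repulsion is arbitrary, and the results extend to the edges and to the tips of the lobes. In particular, these models have no intermediate phase between the insulator and the condensate.

The classical proofs of condensation on a lattice rely on reflection positivity \cite{FSS,DLS,KLS,ALSSY}. They require hard cores and half filling. For finite repulsion, the model with infinite-range hopping was solved in \cite{BD}. The limit of large coordination number was derived in \cite{FPP}, and the resulting mean-field phase diagram was recently determined in \cite{FLPP}. Proofs of condensation for the continuum gas at low density have been announced in \cite{OAI}. For the half-filled fermionic Hubbard model at strong coupling, long-range order has been obtained from a comparison with a reflection positive system \cite{MS}. We know of no earlier proof of condensation in the Bose--Hubbard model with finite repulsion and summable hopping.

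We now define the model. Let $d\geq2$, and let $\caT$ be the set of even functions $t:\bbZ^d\to\bbR$ such that $t(z)\geq0$ for $z\neq0$ and $\|t\|=\sum_z|t(z)|<\infty$. It is a complete metric space for this norm. Let $\Lambda$ be a box in $\bbZ^d$ with periodic boundary conditions. On the bosonic Fock space $\caF_\Lambda$ we consider
\be
\label{defHam}
H_t=-\sum_{x\in\Lambda}\sum_{z\in\bbZ^d}t(z)\,c^\dagger_{x+z}c_x+\tfrac12U\sum_{x\in\Lambda}n_x(n_x-1),
\ee
where $n_x=c^\dagger_xc_x$ and $U>0$. We write $N=\sum_xn_x$. The value $t(0)$ merely shifts the chemical potential. The condensate density of a state is
\be
\rho_0=\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\langle c^\dagger_xc_y\rangle.
\ee
We say that the model {\it condenses at density} $\rho>0$ if the following holds along every sequence of cubes $\Lambda\nearrow\bbZ^d$.
\begin{itemize}
\item[(i)] The $N$-particle ground states satisfy $\liminf\rho_0>0$ whenever $N/|\Lambda|\to\rho$.
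\item[(ii)] If $d\geq3$, the grand-canonical Gibbs states with mean density $\rho$ satisfy $\liminf\rho_0>0$ at every sufficiently low temperature.
\end{itemize}

\begin{theorem}[Condensation at almost every density]\hfill
\label{thmae}

\noindent
Let $t\in\caT$ satisfy $t(z)\geq\varepsilon|z|^{-d-\alpha}$ for all $z\neq0$, with $\varepsilon>0$ and $0<\alpha<\frac{2d}3$. For every $U>0$ there is a closed subset $\caN$ of $(0,\infty)$, of Hausdorff dimension at most $\frac{2\alpha}{2d-\alpha}<1$, such that the model condenses at every density $\rho\notin\caN$.
\end{theorem}

The proof is given in Section \ref{secdensity}. Condensation thus holds on an open set of densities of full Lebesgue measure. The tail can be arbitrarily weak, and the short-range part of $t$ is arbitrary. Dipolar hopping $|z|^{-3}$ in the plane is an example. For $d\geq4$ the theorem includes amplitudes with finite second moment.

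The exceptional set is expected to consist of integers only. We prove this for generic hopping. For an integer $s\geq1$, let $w_s$ be the probability distribution on $\bbZ^d$ given by
\be
\label{defw}
w_s(z)=\prod_{i=1}^d4^{-s}\binom{2s}{s+z_i},\qquad\hat w_s(q)=\prod_{i=1}^d\cos^{2s}\tfrac{q_i}2.
\ee
It has finite support, and its width is of order $\sqrt s$.

\begin{theorem}[Condensation at every non-integer density]\hfill
\label{thmall}
\begin{itemize}
\item[(a)] Let $t'\in\caT$ have finite range, with $t'(z)>0$ for $|z|=1$. Let $0<\lambda\leq1$ and $K\geq2$. If $s$ is large enough, the model with hopping $t'+\lambda w_s$ condenses for all $U\in[\frac1K,K]$ and all $\rho\leq K$ such that $\dist(\rho,\bbZ)\geq\frac1K$.
\item[(b)] There is a dense $G_\delta$ subset $\caG$ of $\caT$ such that, for $t\in\caG$, the model condenses for every $U>0$ and at every non-integer density.
\end{itemize}
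\end{theorem}

Integer densities must be excluded, because these models do have Mott lobes. This is well known for finite range and small hopping. We include a short proof that covers summable hopping.

\begin{theorem}[Mott lobes]\hfill
\label{thmMott}

\noindent
Let $t\in\caT$, with $t(0)=0$ and $t(z)>0$ for $|z|=1$. Let $k\geq1$ be an integer, let $U(k-1)<\mu<Uk$, and assume that
$$
\Delta=\Bigl(\frac{k+1}{Uk-\mu}+\frac k{\mu-U(k-1)}\Bigr)^{-1}-\|t\|>0.
$$
Then $H_t-\mu N$ has a unique ground state in every box. Its density is $k$, the gap above it is at least $\Delta$, and $\rho_0=O(|\Lambda|^{-1})$.
\end{theorem}

Theorems \ref{thmall} and \ref{thmMott} are proved in Section \ref{secMott}. For $t\in\caG$ they give the picture of \cite{FWGF}: there are lobes of integer density, and a condensate appears as soon as the density leaves an integer.

We do not settle the case of purely nearest-neighbor hopping, since the argument needs some long hops. Nor do we determine for which $U$ the model condenses at an integer density.

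The proofs rest on one structural fact. Two independent copies of the model have no sign problem in a basis that mixes the copies (Section \ref{secdouble}). We draw three consequences. First, the diamagnetic inequality in this basis gives an infrared bound, so that a small amount of coherence at one scale implies condensation (Section \ref{secIR}). Second, the ground state pressure in a symmetry-breaking field $h$ obeys the differential inequality $\partial_\mu^2p\leq(\partial_hp)^3/4h$. It follows that if this coherence is absent, the model with the long hops removed is nearly incompressible, and this can happen only on a small set of densities (Section \ref{secdensity}). Third, a nearly incompressible state of this kind has nearly integer density when the hopping has finite range (Section \ref{secMott}).

Several ingredients have precedents. Doubling goes back to Ginibre \cite{Gin} and Lebowitz \cite{Leb}. It was used for bosons by Miyao \cite{Miy}, and the doubled Hamiltonian has the structure of the loop models of \cite{Uel}. Longitudinal and transverse responses are compared in \cite{FLPP} for a single site and in \cite{MS} for fermions. The latter work also bounds currents by inserting phases in a positive representation. Gaps induced by a field were obtained for spin systems from the Lee--Yang property \cite{RT,BGLW}. The diamagnetic inequality is due to Simon \cite{Sim}. We pass from Duhamel functions to equal times in the manner of \cite{DLS}, and the use of differential inequalities is inspired by \cite{ABF}. Section \ref{secMott} ends with the flux insertion argument of \cite{LSM,Osh,Has}. To our knowledge, the infrared bound of Lemma \ref{lemIR}, the differential inequality, and the way they are combined are new.

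\section{Two-copy representation}
\label{secdouble}

Let
\be
H=H_t-\mu N-h\sum_x(c_x+c_x^\dagger),\qquad h\geq0.
\ee
We denote its eigenvalues by $E_0\leq E_1\leq\dots$, and we set $p_\Lambda(t;\mu,h)=-E_0/|\Lambda|$. This function is convex in $(\mu,h)$. It converges, locally uniformly, to a limit $p(t;\mu,h)$ when all sides of $\Lambda$ tend to infinity; see the appendix. We write $A(\tau)=\e{\tau H}A\e{-\tau H}$ and $\langle A;B\rangle=\langle AB\rangle-\langle A\rangle\langle B\rangle$.

Consider $\bfH=H\otimes1+1\otimes H$ on $\caF_\Lambda\otimes\caF_\Lambda$. Superscripts distinguish the two copies, and $\lla\cdot\rra$ denotes the product of two identical states. We introduce two new species of bosons,
\be
a_x=\tfrac1{\sqrt2}\bigl(c_x^{(1)}+c_x^{(2)}\bigr),\qquad b_x=\tfrac\ii{\sqrt2}\bigl(c_x^{(1)}-c_x^{(2)}\bigr).
\ee
Let $\bar n_x=a_x^\dagger a_x+b_x^\dagger b_x=n_x^{(1)}+n_x^{(2)}$ and $Q_x=a_x^2+b_x^2=2c_x^{(1)}c_x^{(2)}$. Since $Q_x^\dagger Q_x=4n_x^{(1)}n_x^{(2)}$, we have
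\begin{multline}
\label{doubled}
\bfH=-\sum_{x,z}t(z)\bigl(a^\dagger_{x+z}a_x+b^\dagger_{x+z}b_x\bigr)-\sqrt2\,h\sum_x(a_x+a_x^\dagger)\\
+\sum_x\Bigl[\tfrac12U\bar n_x(\bar n_x-1)-\mu\bar n_x-\tfrac14UQ_x^\dagger Q_x\Bigr].
\end{multline}
{\it All off-diagonal entries of $\bfH$ are nonpositive in the basis of occupation numbers of $a$ and $b$.} Theorem \ref{thmPF} therefore applies to $\bfH$, as well as to $H$. The exchange of the two copies is $(-1)^{N_b}$, where $N_b$ is the number of $b$-particles. The sectors of even and odd $N_b$ are thus the symmetric and antisymmetric tensors.

The first consequence is obtained by the overlap argument of Lieb and Mattis \cite{LM}.

\begin{lemma}
\label{lemconvex}
Assume that $t(z)>0$ for $|z|=1$. For each $N\geq1$, the $N$-particle ground state of $H_t$ is the unique ground state in $\caF_\Lambda$ for some $\mu$, at $h=0$.
\end{lemma}

\begin{proof}
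Let $E(N)$ be the $N$-particle ground state energy, and let $h=\mu=0$. Restrict $\bfH$ to the sector with $2N$ particles and even $N_b$. It is irreducible there, because particles can hop anywhere, and two $b$-particles on one site can turn into $a$-particles. Its ground state is therefore unique and strictly positive. It overlaps the nonnegative vector $(Q_0^\dagger)^N|0\rangle$, which has $N$ particles in each copy, so its energy is $2E(N)$. The symmetrized product of the ground states with $N+1$ and $N-1$ particles is another eigenvector in this sector. Hence $E(N+1)+E(N-1)>2E(N)$. Any $\mu$ strictly between $E(N)-E(N-1)$ and $E(N+1)-E(N)$ has the required property.
\end{proof}

By an {\it equilibrium state} we mean a Gibbs state of $H$ at $h=0$ and inverse temperature $\beta\geq1$, or a canonical ground state. By Lemma \ref{lemconvex}, the latter is a limit of the former as $\beta\to\infty$ in a fixed box, and we refer to it by $\beta=\infty$.

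In Sections \ref{secdouble}--\ref{secdensity} we fix $K\geq2$. We assume that $\|t\|\leq K$, that $U\in[\frac1K,K]$, and that equilibrium states have density in $[\frac1{2K},2K]$. Constants $C,c>0$ depend only on $d$ and $K$. The entropy per site of a state with density $\rho$ is at most $(\rho+1)\log(\rho+1)-\rho\log\rho$. The variational principle then gives the first of the bounds
\be
\label{apriori}
\frac{\langle H_t-\mu N\rangle}{|\Lambda|}\leq-p_\Lambda(t;\mu,0)+\frac C\beta,\qquad|\mu|\leq C.
\ee
The second follows from the first and from $H_t\geq-\|t\|N$, by testing $p_\Lambda$ on the vacuum and on the configuration with $\lceil3K\rceil$ particles per site.

\section{Infrared bound}
\label{secIR}

Let $\hat c_q=|\Lambda|^{-1/2}\sum_x\e{-\ii qx}c_x$, where $q\in(-\pi,\pi]^d$ runs over the dual lattice, and let $\gamma(q)=\langle\hat c_q^\dagger\hat c_q\rangle$. Then $\rho_0=\gamma(0)/|\Lambda|$. We measure coherence on the scale $\sqrt s$ by
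\be
\label{defG}
G_s=\frac1{|\Lambda|}\sum_q\hat w_s(q)\gamma(q)=\frac1{|\Lambda|}\sum_{x,z}w_s(z)\langle c^\dagger_{x+z}c_x\rangle.
\ee
Throughout this section we assume that
\be
\label{hyp}
t(z)\geq\lambda w_s(z)\quad\text{for all }z\neq0,\qquad0<\lambda\leq1.
\ee

\begin{proposition}
\label{propcriterion}
There is a constant $C_1=C_1(d,K)$ with the following property. Let
\be
\label{defg}
g=C_1\lambda^{-1/2}s^{-d/2}.
\ee
Assume that $\beta=\infty$, or that $d\geq3$ and $\beta\geq C_1/(\lambda g)$. Then every equilibrium state in a cube with $G_s\geq g$ satisfies $\rho_0\geq g/2$.
\end{proposition}

This is a consequence of the following infrared bound. Here $D=\|t\|+|\mu|+2U\rho$, where $\rho$ is the density of the state. Notice that $D\leq C$ by \eqref{apriori}.

\begin{lemma}
\label{lemIR}
Every Gibbs state at $h=0$ satisfies
$$
\frac1{|\Lambda|}\sum_q|q|^2\,\hat w_s(q)^2\,\gamma(q)^2\min\Bigl(\beta,\frac{\gamma(q)}{2D}\Bigr)\leq\frac{8d\,G_s}{\lambda s}.
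$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propcriterion}]
Let $S=8dG_s/(\lambda s)$. We apply H\"older's inequality to the modes with $\gamma(q)\leq2D\beta$, and the Cauchy--Schwarz inequality to the others. This gives
$$
G_s-\rho_0\leq(2DS)^{1/3}\Bigl(\frac1{|\Lambda|}\sum_{q\neq0}\frac{\hat w_s(q)^{1/2}}{|q|}\Bigr)^{2/3}+\Bigl(\frac S\beta\Bigr)^{1/2}\Bigl(\frac1{|\Lambda|}\sum_{q\neq0}\frac1{|q|^2}\Bigr)^{1/2}.
$$
We have $\hat w_s(q)\leq\e{-s|q|^2/4}$. Since $d\geq2$, comparison with an integral bounds the first average by $Cs^{-(d-1)/2}$. The second average is bounded if $d\geq3$. In any dimension, the second term vanishes as $\beta\to\infty$ in a fixed box. In both cases of the proposition we obtain
$$
G_s-\rho_0\leq C\Bigl(\frac{G_s}{\lambda s^d}\Bigr)^{1/3}+C\Bigl(\frac{G_s}{\beta\lambda s}\Bigr)^{1/2}.
$$
If $C_1$ is large enough and $G_s\geq g$, each term is at most $G_s/4$.
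\end{proof}

\begin{proof}[Proof of Lemma \ref{lemIR}]
Fix a direction $i$. We couple the long hops of the two species to opposite vector potentials. That is, we define $\bfH_\eta$ by replacing $t(z)$ in \eqref{doubled} with
$$
t(z)-\lambda w_s(z)+\lambda w_s(z)\e{\pm\ii\eta z_i},
$$
with the upper sign for $a$ and the lower sign for $b$. By \eqref{hyp} and Theorem \ref{thmPF}~(b), the function $\Tr\e{-\beta\bfH_\eta}$ is maximal at $\eta=0$. We have $\bfH_\eta=\bfH+\eta J+\frac12\eta^2I+O(\eta^3)$, with
\begin{align*}
J&=\lambda\sum_q\partial_i\hat w_s(q)\,(\hat a_q^\dagger\hat a_q-\hat b_q^\dagger\hat b_q)
=\lambda\sum_q\partial_i\hat w_s(q)\,\bigl(\hat c_q^{(1)\dagger}\hat c_q^{(2)}+\hat c_q^{(2)\dagger}\hat c_q^{(1)}\bigr),\\
I&=-\lambda\sum_q\partial_i^2\hat w_s(q)\,\bigl(\hat c_q^{(1)\dagger}\hat c_q^{(1)}+\hat c_q^{(2)\dagger}\hat c_q^{(2)}\bigr).
\end{align*}
The second derivative of the trace is nonpositive, so $\int_0^\beta\lla J(\tau)J\rra\,\dd\tau\leq\lla I\rra$.

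The left side factorizes, because the copies are independent. Let $f_q(\tau)=\langle\hat c_q^\dagger(\tau)\hat c_q\rangle$, so that $\langle\hat c_q(\tau)\hat c_q^\dagger\rangle=f_q(\beta-\tau)$. We use gauge and translation invariance on the left side, and $-\partial_i^2\hat w_s\leq\frac s2\hat w_s$ on the right side. The result is
\be
\label{bubble}
2\lambda^2\sum_q\bigl(\partial_i\hat w_s(q)\bigr)^2\int_0^\beta f_q(\tau)f_q(\beta-\tau)\,\dd\tau\leq\lambda s|\Lambda|G_s.
\ee

The function $f_q$ is a positive combination of exponentials, hence convex. It satisfies $f_q(0)=\gamma(q)$ and $f_q(\beta)=\gamma(q)+1$, so that $f_q'(0)\leq\frac1\beta\leq f_q'(\beta)$. Moreover
\be
\label{doublecomm}
f_q'(\beta)-f_q'(0)=\bigl\langle[\hat c_q,[H,\hat c_q^\dagger]]\bigr\rangle=-\hat t(q)-\mu+2U\rho\leq D.
\ee
Thus $f_q'(0)\geq-D$ and $f_q'(\beta)\leq D+\frac1\beta$. By convexity, both $f_q(\tau)$ and $f_q(\beta-\tau)$ are at least $\gamma(q)-D\tau$ for $0\leq\tau\leq\beta$. The integral in \eqref{bubble} is therefore at least $\frac14\gamma(q)^2\min(\beta,\gamma(q)/2D)$. Finally, $|\partial_i\hat w_s(q)|\geq\frac s2|q_i|\hat w_s(q)$, because $|\tan\frac{q_i}2|\geq\frac{|q_i|}2$. The lemma follows by summing over $i$.
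\end{proof}

\section{Density bounds}
\label{secdensity}

We now show that $G_s$ is rarely smaller than $g$. To this end we remove the hops $\lambda w_s$ and study the remaining model in a field.

For $h>0$ the operator $H$ is irreducible, so it has a unique positive ground state $\psi$, which is translation invariant. We define
\be
M=\langle c_0\rangle=\tfrac12\partial_hp_\Lambda>0,\qquad m=\frac hM,\qquad\rho_\Lambda(\mu,h)=\partial_\mu p_\Lambda.
\ee
The quantity $m$ plays the role of a mass.

\begin{proposition}
\label{propcompare}
There is a constant $c_1=c_1(d,K)\in(0,1]$ with the following property. Assume \eqref{hyp} and $g\leq1$. Let $t'\in\caT$ satisfy $\|t-t'-\lambda w_s\|\leq c_1\lambda g$, and set $h=\lambda\sqrt g$. Suppose that the model with hopping $t$ does not condense at a density $\rho\in[\frac1K,K]$. Then there is $\mu\in[-C,C]$ such that the model with hopping $t'$ satisfies
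$$
m(\mu',h)\geq\frac\lambda8,\qquad|\rho_\Lambda(\mu',h)-\rho|\leq2^8g,
$$
for all $|\mu'-\mu|\leq\lambda/8$ and all boxes whose sides are long enough.
\end{proposition}

We need several properties of the ground state in a field. Let
$$
X_x=c_x+c_x^\dagger,\qquad Y_x=\ii(c_x-c_x^\dagger),\qquad j_{xy}=\ii(c_x^\dagger c_y-c_y^\dagger c_x).
$$
For $\tau\geq0$, set $F(x,\tau)=\langle Y_x(\tau)Y_0\rangle$ and $F(\tau)=\sum_xF(x,\tau)$.

\begin{lemma}
\label{lemfield}
The following statements hold for all $t\in\caT$, $U>0$, $\mu\in\bbR$, $h>0$, and all boxes.
\begin{itemize}
\item[(a)] $|\langle X_x(\tau);X_0\rangle|\leq F(x,\tau)$, and
$$
|\langle n_x(\tau)Y_0\rangle|\leq MF(x,\tau),\qquad|\langle j_{xy}(\tau)Y_0\rangle|\leq M\bigl(F(x,\tau)+F(y,\tau)\bigr).
$$
\item[(b)] $\int_0^\infty F=1/m$, and $\int_\tau^\infty F\leq\e{-m\tau}/m$.
\item[(c)] $\partial_\mu^2p_\Lambda\leq2h^2/m^3$, $\;|\partial_\mu M|\leq M/m$, and $|\partial_\mu m|\leq1$.
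\item[(d)] If $t(z)>0$ for $|z|=1$, then $E_1-E_0\geq m$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propcompare}]
Let $\tilde t=t'+\lambda w_s$. We abbreviate $p'_\Lambda(\mu,h)=p_\Lambda(t';\mu,h)$, and we denote its limit by $p'$.

We first use the ground state for $(t',\mu,h')$, with $h'>0$, as a trial state for $H_{\tilde t}-\mu N$. In this state $G_s\geq\gamma(0)/|\Lambda|\geq M^2$, because $\hat w_s\geq0$. Hence
\be
\label{trial}
p_\Lambda(\tilde t;\mu,0)\geq p'_\Lambda(\mu,h')-2h'M+\lambda M^2\geq p'_\Lambda(\mu,h')-\frac{h'^2}\lambda.
\ee

Next we use the failure of condensation. By Proposition \ref{propcriterion}, there is a sequence of equilibrium states for $t$, in growing cubes, whose densities tend to $\rho$ and which satisfy $G_s<g$. Their common inverse temperature $\beta\leq\infty$ can be taken as large as we wish. By \eqref{apriori} we may assume that their chemical potentials converge to some $\mu\in[-C,C]$. Ground state densities are bounded for such $\mu$, since $U\geq1/K$. Replacing $t$ by $\tilde t$ therefore changes both sides of the energy bound in \eqref{apriori} by at most $C\|t-\tilde t\|$. If $c_1$ is small and $\beta$ is large, these states satisfy
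$$
\limsup\frac{\langle H_{\tilde t}-\mu N\rangle}{|\Lambda|}\leq-p(\tilde t;\mu,0)+\lambda g.
$$
We use them as trial states for $H_{t'}-\mu'N$. By \eqref{defG}, removing the hops $\lambda w_s$ costs $\lambda G_s<\lambda g$ per site. Together with \eqref{trial}, this gives
\be
\label{key}
p'(\mu',0)\geq p'(\mu,h')-\frac{h'^2}\lambda-2\lambda g+\rho(\mu'-\mu)\qquad\text{for all }\mu'\in\bbR,\ h'>0.
\ee
This inequality concerns infinite-volume pressures, so we can now use boxes of any shape.

Take $\mu'=\mu$ and $h'=2h$ in \eqref{key}. We get $p'(\mu,2h)-p'(\mu,0)\leq6\lambda g$. The pressure is convex and increasing in the field, so for large boxes
$$
2hM(\mu,h)\leq p'_\Lambda(\mu,2h)-p'_\Lambda(\mu,0)\leq8\lambda g.
$$
Thus $m(\mu,h)\geq\lambda/4$. By Lemma \ref{lemfield} (c), for $|\mu'-\mu|\leq\lambda/8$ we have
$$
m(\mu',h)\geq\lambda/8,\qquad\partial_\mu^2p'_\Lambda(\mu',h)\leq2^{10}g/\lambda.
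$$
It follows that $|\rho_\Lambda(\mu',h)-\rho_\Lambda(\mu,h)|\leq2^7g$, and that
$$
p'_\Lambda(\mu\pm\tfrac\lambda8,0)\leq p'_\Lambda(\mu\pm\tfrac\lambda8,h)\leq p'_\Lambda(\mu,h)\pm\tfrac\lambda8\rho_\Lambda(\mu,h)+8\lambda g.
$$
Comparing with \eqref{key} for $h'=h$ and $\mu'=\mu\pm\frac\lambda8$, we find $|\rho-\rho_\Lambda(\mu,h)|\leq88g+o(1)$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemfield}]
(a) The vector $\Omega=\psi\otimes\psi$ is the unique ground state of $\bfH$. Up to a phase, it is therefore nonnegative in the $(a,b)$ basis. For an operator $A$ on $\caF_\Lambda$, let $\delta A=(A^{(1)}-A^{(2)})/\sqrt2$. Suppose that the entries of $\delta A$ and $\delta B$ are bounded in modulus by those of operators $A'$ and $B'$. Since $\e{-\tau\bfH}$ has nonnegative entries,
\be
\label{dom}
|\langle A(\tau);B\rangle|=|\lla\delta A(\tau)\,\delta B\rra|\leq\lla A'(\tau)B'\rra.
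\ee
A direct computation gives
$$
\delta Y_x=b_x+b_x^\dagger,\qquad\delta X_x=\ii(b_x^\dagger-b_x),\qquad\delta(c_x^\dagger c_y)=\tfrac\ii{\sqrt2}(b_x^\dagger a_y-a_x^\dagger b_y).
$$
Since $\langle Y_x\rangle=0$, the bound on $\langle X_x(\tau);X_0\rangle$ follows. The entries of $\delta(c_x^\dagger c_y)$ are bounded by those of $B_{xy}/\sqrt2$, where
\be
\label{defB}
B_{xy}=b_x^\dagger a_y+a_x^\dagger b_y=\ii\bigl(c_x^{(2)\dagger}c_y^{(1)}-c_x^{(1)\dagger}c_y^{(2)}\bigr).
\ee
This operator is linear in each copy, so its correlations factorize:
$$
|\langle(c_x^\dagger c_y)(\tau)Y_0\rangle|\leq\tfrac1{\sqrt2}\lla B_{xy}(\tau)\,\delta Y_0\rra=\ii M\langle(c_y-c_x^\dagger)(\tau)Y_0\rangle.
$$
For $x=y$ this is the bound on $n_x$. Adding the same inequality with $x$ and $y$ exchanged gives the bound on $j_{xy}$.

(b) Let $Y=\sum_xY_x$. We have $[H,N]=\ii hY$, and $\langle N(\tau)Y_0\rangle\to0$ as $\tau\to\infty$. Hence
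$$
\langle N(\tau)Y_0\rangle=-\ii h\int_\tau^\infty F.
$$
Since $\psi$ is real,
\be
\label{contact}
\langle n_xY_0\rangle=\tfrac12\langle[n_x,Y_0]\rangle=-\ii M\delta_{x,0}.
\ee
This gives $h\int_0^\infty F=M$. By (a) we also have $h\int_\tau^\infty F\leq MF(\tau)$. This is a differential inequality for $\int_\tau^\infty F$, and integrating it proves (b).

(c) Write $F(\tau)=|\Lambda|^{-1}\langle Y\e{-\tau(H-E_0)}Y\rangle=\int\e{-\omega\tau}\dd\nu(\omega)$. By (b), the positive measure $\nu$ is supported on $[m,\infty)$, and $\int\omega^{-1}\dd\nu=1/m$. We have $(H-E_0)N\psi=\ii hY\psi$. Second-order perturbation theory and (a) then give
$$
\partial_\mu^2p_\Lambda=2h^2\int\frac{\dd\nu(\omega)}{\omega^3}\leq\frac{2h^2}{m^3},\qquad
\partial_h^2p_\Lambda=2\int_0^\infty\sum_x\langle X_x(\tau);X_0\rangle\,\dd\tau\leq\frac2m.
$$
By joint convexity, $|2\partial_\mu M|^2\leq\partial_\mu^2p_\Lambda\,\partial_h^2p_\Lambda\leq4M^2/m^2$. Finally $|\partial_\mu m|=m|\partial_\mu M|/M\leq1$.

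(d) The lowest eigenvalue of $\bfH$ on antisymmetric tensors is $E_0+E_1$. This sector is irreducible. Indeed, the field creates and removes $a$-particles, pairs of $b$-particles can meet and turn into $a$-particles, and the last $b$-particle can hop anywhere. The corresponding eigenvector is therefore strictly positive, and it overlaps the nonnegative vector $\sum_x(b_x+b_x^\dagger)\Omega$. Hence $\nu$ has an atom at $E_1-E_0$, which must be at least $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmae}]
Let $K$ be large enough that $\|t\|\leq K$ and $U\in[\frac1K,K]$. The binomial distribution satisfies
$$
w_s(z)\leq Cs^{-d/2}\e{-|z|^2/2s}\leq Cs^{\alpha/2}|z|^{-d-\alpha}.
$$
Thus \eqref{hyp} holds with $\lambda=c\varepsilon s^{-\alpha/2}$ for all large $s$. Then $g$ is a constant multiple of $s^{-(2d-\alpha)/4}$, and it tends to zero. We apply Proposition \ref{propcompare} with $t'=t-\lambda w_s$.

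Let $\mu_j$ be the points of $\frac\lambda8\bbZ$ in $[-C-1,C+1]$. There are $O(1/\lambda)$ of them. Choose a sequence of growing boxes along which each $\rho_\Lambda(\mu_j,h)$ converges, to $\rho_j$ say. By the proposition, every density in $[\frac1K,K]$ at which the model does not condense lies within $2^8g$ of some $\rho_j$. These densities, and their closure, are thus covered by $O(s^{\alpha/2})$ closed intervals of length $O(s^{-(2d-\alpha)/4})$. This holds for all large $s$, so the dimension of the closure is at most $2\alpha/(2d-\alpha)$. The theorem follows since $K$ is arbitrarily large.
\end{proof}

\section{Mott states}
\label{secMott}

When $t'$ has finite range, the densities $\rho_j$ that appear in the last proof can be identified.

\begin{proposition}
\label{propinteger}
Let $t\in\caT$ satisfy $t(z)=0$ for $|z|_\infty>r$, and $t(z)>0$ for $|z|=1$. For every $\kappa>0$ there is $h_0>0$, depending only on $d,r,\|t\|,\kappa$, with the following property. Fix $U>0$, $\mu\in\bbR$ and $0<h\leq h_0$. Let $\Lambda$ have sides $L_i=1+i\,d!\,L$, $i=1,\dots,d$. If $L$ is large enough and $m(\mu,h)\geq\kappa$, then
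$$
\dist\bigl(\rho_\Lambda(\mu,h),\bbZ\bigr)\leq4h^2/\kappa^2.
$$
\end{proposition}

\begin{proof}
In this proof $C,c$ depend only on $d,r,\|t\|,\kappa$, and $|x|$ is the sup-norm distance from $0$ in the periodic box.

{\it Decay in space.} Consider any field $h'>0$ for which $m\geq\kappa/2$, and let $\chi(x)=\int_0^\infty F(x,\tau)\,\dd\tau$. The continuity equation reads
$$
[H,n_x]=\ii h'Y_x-\ii\sum_yt(x-y)j_{xy}.
$$
We insert it in $\partial_\tau\langle n_x(\tau)Y_0\rangle$, integrate over $\tau\geq0$, and sum over $|x|>R$, where $R\geq0$. The boundary terms vanish by \eqref{contact}, and the currents inside the region cancel. Lemma \ref{lemfield} (a) then gives
$$
h'\sum_{|x|>R}\chi(x)\leq M\sum_{|x|>R,\,|y|\leq R}t(x-y)\bigl(\chi(x)+\chi(y)\bigr).
$$
With $\Sigma(R)=\sum_{|x|>R}\chi(x)$, this implies $m\Sigma(R+r)\leq\|t\|\bigl(\Sigma(R-r)-\Sigma(R+r)\bigr)$. Since $\Sigma\leq1/m$, iteration yields
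\be
\label{decay}
\sum_{|x|>R}\chi(x)\leq C\e{-cR}.
\ee

{\it Removing the field.} The formulas for $\delta X$ and $\delta Y$ give
$$
F(x,\tau)-\langle X_x(\tau);X_0\rangle=2\lla b_x(\tau)b_0\rra+2\lla b_x^\dagger(\tau)b_0^\dagger\rra.
$$
We have $\lla b_x(\tau)b_0\rra=M^2-\langle c_x(\tau)c_0\rangle\leq M^2$, by positivity in a single copy. The same bound holds for the last term. Hence the left side lies between $0$ and $\min(4M^2,2F(x,\tau))$. Its sum over $x$ and integral over $\tau$ is $M/h'-\partial_hM$.

We use the bound $4M^2$ when $|x|\leq R$ and $\tau\leq R$. Elsewhere we use \eqref{decay} and Lemma \ref{lemfield} (b). We choose $R=M^{-1/(d+1)}$, which is at least 1 if $h'\leq\kappa/2$. Then
$$
0\leq\frac M{h'}-\partial_hM\leq CM^2R^{d+1}+C\e{-cR}\leq CM.
$$
In other words, $|\partial_h(1/m)|\leq C/m\leq2C/\kappa$ as long as $m\geq\kappa/2$. Let $h_0=\min(\kappa/2,1/4C)$. By continuity, $m(\mu,h)\geq\kappa$ implies that $m(\mu,h')\geq\kappa/2$ for all $0<h'\leq h$.

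We now let $h'\to0$ in the fixed box. By Lemma \ref{lemfield} (d), the operator $H$ at zero field has gap $E_1-E_0\geq\kappa/2$. Its ground state $\psi$ is therefore unique and has a definite particle number $N$. It inherits \eqref{decay}. Moreover, $|\partial_h\rho_\Lambda|=2|\partial_\mu M|\leq8h'/\kappa^2$ by Lemma \ref{lemfield} (c), so that
$$
\bigl|\rho_\Lambda(\mu,h)-N/|\Lambda|\bigr|\leq4h^2/\kappa^2.
$$
The sides $L_i$ are pairwise coprime. It is thus enough to show that each of them divides $N$. We treat $L_1$, and from now on the field is zero.

{\it Insensitivity to a twist.} Let $H_\theta$ be obtained from $H$ by giving a phase $\e{\pm\ii\theta}$ to the hops that cross a fixed plane orthogonal to the first axis, the sign depending on their direction. Let $E_0(\theta)\leq E_1(\theta)$ be its lowest eigenvalues. We claim that
\be
\label{twist}
E_0(\theta)\leq E_0+\tfrac12\theta^2E_0''(0)\quad\text{for all }\theta.
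\ee
Indeed, $\psi$ is strictly positive on $N$-particle configurations $\sigma$, and its first-order correction is purely imaginary. The correction therefore has the form $\ii\theta\varphi\psi$, with $\varphi$ a real function of $\sigma$. The energy of the trial state $\e{\ii\theta\varphi}\psi$ is
$$
E_0+\sum_{\sigma\neq\sigma'}|H_{\sigma\sigma'}|\,\psi(\sigma)\psi(\sigma')\bigl(1-\cos\theta u_{\sigma\sigma'}\bigr),
$$
with real numbers $u_{\sigma\sigma'}$ that do not depend on $\theta$. It agrees with $E_0(\theta)$ to second order at $\theta=0$. The bound $1-\cos v\leq v^2/2$ then proves \eqref{twist}.

To estimate $E_0''(0)$, we add a twist $\theta'$ across a parallel plane at distance $\lfloor L_1/2\rfloor$. By gauge invariance the energy depends only on $\theta+\theta'$, so $E_0''(0)$ equals the mixed derivative. No hop crosses both planes. Therefore
$$
E_0''(0)=-2\,{\rm Re}\int_0^\infty\langle J(\tau);J'\rangle\,\dd\tau,
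$$
where $J$ and $J'$ are the total currents through the two planes. The bound \eqref{dom} still holds, since the ground state is unique. Using \eqref{defB} and gauge invariance, we get
\begin{align*}
|\langle(c_x^\dagger c_y)(\tau);c_{x'}^\dagger c_{y'}\rangle|&\leq\tfrac12\lla B_{xy}(\tau)B_{x'y'}\rra
=\langle c_x^\dagger(\tau)c_{y'}\rangle\langle c_y(\tau)c_{x'}^\dagger\rangle\\
&\leq F(x-y',\tau)F(y-x',\tau).
\end{align*}
Now $F(x,\tau)\leq\langle Y_0^2\rangle=2N/|\Lambda|+1$, which is bounded uniformly in $L$ because $U>0$. By \eqref{decay}, $E_0''(0)=O(|\Lambda|^2\e{-cL})$. Hence $E_0(\theta)\leq E_0+\kappa/8$ for all $\theta\in[0,2\pi]$ when $L$ is large.

{\it Flux insertion.} Twisting both copies by $\theta$ only adds phases to the off-diagonal entries of \eqref{doubled}. Theorem \ref{thmPF} (b), applied in the sector of odd $N_b$, gives $E_0(\theta)+E_1(\theta)\geq E_0+E_1$. It follows that
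$$
E_1(\theta)-E_0(\theta)\geq\tfrac\kappa2-2\bigl(E_0(\theta)-E_0\bigr)\geq\tfrac\kappa4,\qquad0\leq\theta\leq2\pi.
$$
The operator $H_\theta$ is unitarily equivalent to the translation invariant Hamiltonian with hopping $t(z)\e{\ii\theta z_1/L_1}$. The ground state of the latter is unique for all $\theta\in[0,2\pi]$, so its momentum does not depend on $\theta$. At $\theta=2\pi$ this ground state is $\exp(2\pi\ii\sum_xx_1n_x/L_1)\psi$. Its momentum differs from that of $\psi$ by $\pm2\pi N/L_1$. Hence $L_1$ divides $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmall}]
Let $t'$, $\lambda$ and $K$ be as in (a). Increasing $K$ only strengthens the claim, so we may assume that $K\geq\|t'\|+2$. Let $h_0$ be given by Proposition \ref{propinteger} for $t'$ and $\kappa=\lambda/8$. Take $s$ so large that $\lambda\sqrt g\leq h_0$ and $2^9g<1/K$.

Consider any $t\in\caT$ that satisfies \eqref{hyp} and $\|t-t'-\lambda w_s\|\leq c_1\lambda g$. Suppose that the model does not condense for some $U,\rho\in[\frac1K,K]$. Propositions \ref{propcompare} and \ref{propinteger}, with $h=\lambda\sqrt g$, give
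$$
\dist(\rho,\bbZ)\leq2^8g+4h^2/\kappa^2=2^9g<1/K.
$$
Taking $t=t'+\lambda w_s$ proves (a).

Let $\caO_K$ be the interior of the set of all $t\in\caT$ for which the conclusion of (a) holds. Since $w_s$ has finite support, the two conditions that we imposed on $t$ hold in a neighborhood of $t'+\lambda'w_s$ when $\lambda'$ is slightly larger than $\lambda$. So $\caO_K$ contains a point within distance $2\lambda$ of $t'$. The admissible $t'$ are dense in $\caT$, and $\lambda$ is arbitrary, so $\caO_K$ is dense. By Baire's theorem, $\caG=\bigcap_{K=2}^\infty\caO_K$ is a dense $G_\delta$ set. This proves (b).
\end{proof}

The proof also provides concrete elements of $\caG$. Start from nearest-neighbor hopping, and add terms $\lambda_jw_{s_j}$ one at a time. Choose each $\lambda_j$ small enough to remain inside the neighborhoods found so far, and then choose $s_j$ large. The sum of the $\lambda_j$ can be made arbitrarily small.

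\begin{proof}[Proof of Theorem \ref{thmMott}]
Consider the hopping $ut$, with $0\leq u\leq1$, at zero field. At $u=0$ the ground state is unique and has $k$ particles on each site. As long as it remains unique, it is gauge invariant and its density is constant. Let $\Gamma$ denote its time-ordered correlation functions, with the creation operators listed first. Set
$$
\chi(u)=\int_0^\infty F(\tau)\,\dd\tau=\sum_x\int_{\bbR}\Gamma\bigl((x,\tau);(0,0)\bigr)\,\dd\tau.
$$
For any four space-time points, the time-ordered expectation of $a_1^\dagger a_2^\dagger b_3b_4$ is nonnegative. Writing it in terms of the two copies gives the Lebowitz inequality
$$
\Gamma(1,2;3,4)\leq\Gamma(1;3)\Gamma(2;4)+\Gamma(1;4)\Gamma(2;3).
$$
By Duhamel's formula, $\chi'(u)$ is the sum and integral of the truncated correlation between $c_x^\dagger(\tau)c_0$ and a hopping term. The inequality therefore gives $\chi'(u)\leq\|t\|\chi(u)^2$. An explicit computation shows that $1/\chi(0)=\Delta+\|t\|$, so $1/\chi(u)\geq\Delta$.

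Letting $h\to0$ in Lemma \ref{lemfield} (b) and (d), we see that the gap is at least $1/\chi(u)\geq\Delta$ for $u>0$. The gap therefore cannot close, and the ground state remains unique up to $u=1$. Finally, the Cauchy--Schwarz inequality for the measure $\nu$ and the double commutator in \eqref{doublecomm} give $\gamma(0)^2\leq F(0)^2\leq\chi(1)|F'(0)|\leq D/\Delta$. Thus $\rho_0=O(|\Lambda|^{-1})$.
\end{proof}

\appendix
\section{Positivity and thermodynamic limit}

We collect here the standard facts used above; see \cite[Section XIII.12]{RS} and \cite{Sim}.

\begin{theorem}[Perron--Frobenius and diamagnetic inequality]\hfill
\label{thmPF}

\noindent
Let $A,A'$ be self-adjoint operators on $\ell^2(S)$, with $S$ countable. Assume that they are bounded below, that they have compact resolvent, and that finitely supported vectors form a core for both. Assume that $A_{\sigma\sigma'}\leq0$ for $\sigma\neq\sigma'$.
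\begin{itemize}
\item[(a)] The entries of $\e{-\tau A}$ are nonnegative, and $A$ has a nonnegative ground state. If any two points of $S$ are joined by a chain of nonzero entries of $A$, the ground state is unique and strictly positive.
\item[(b)] If $A'_{\sigma\sigma}\geq A_{\sigma\sigma}$ for all $\sigma$, and $|A'_{\sigma\sigma'}|\leq-A_{\sigma\sigma'}$ for $\sigma\neq\sigma'$, then $|(\e{-\tau A'})_{\sigma\sigma'}|\leq(\e{-\tau A})_{\sigma\sigma'}$. In particular $\Tr\e{-\tau A'}\leq\Tr\e{-\tau A}$, and the lowest eigenvalue of $A'$ is at least that of $A$.
\end{itemize}
\end{theorem}

For finite $S$, the bounds on the entries follow from $\e{-\tau A}=\lim_n(1-\tau A/n)^n$. The general case follows by truncation. The hypotheses hold for our Hamiltonians. Indeed, in a fixed box the interaction conserves the particle number and is bounded below by $cN^2-C$, and all other terms are infinitesimally small with respect to it. For the same reason, eigenvectors lie in the domain of every power of $N$, and analytic perturbation theory applies.

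To obtain the limit of $p_\Lambda$, divide $\Lambda$ into cubes of side $\ell$ and a remainder of volume $o(|\Lambda|)$. Remove all hops that do not stay inside one cube. The removed terms are bounded, as quadratic forms, by
$$
\sum_x\epsilon_xn_x\leq\delta\sum_xn_x^2+\frac1{4\delta}\sum_x\epsilon_x^2,
$$
where $\epsilon_x$ is the total amplitude removed at $x$ and $\delta>0$ is arbitrary. Since $t$ is summable, $|\Lambda|^{-1}\sum_x\epsilon_x^2$ tends to zero as first $\Lambda\nearrow\bbZ^d$ and then $\ell\to\infty$. Since $U>0$, ground states have $\sum_x\langle n_x^2\rangle=O(|\Lambda|)$, with or without these hops. Letting $\delta\to0$ at the end, we see that $\limsup p_\Lambda$ and $\liminf p_\Lambda$ are both approximated by the pressure of one large cube with free boundary conditions. The limit therefore exists. It is locally uniform by convexity.

\end{document}
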